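\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\eN}{\hat{\mathrm e}_N}
\newcommand{\sn}{\mathfrak s}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Low temperature expansions with factorial remainders]{Low temperature expansions with factorial remainder bounds for classical $O(N)$ vector models in dimension two and higher}
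\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the low-temperature expansion of the spin correlations of classical $O(N)$ vector models, for every $N\ge2$. In dimension two, we prove that the perturbative series of the $O(N)$-invariant correlations is asymptotic in infinite volume, with a remainder at order $n$ of at most $C^{n+1}(n!)^2T^n$. In dimension three and higher the bound is $C^{n+1}n!\,T^n$, and for nearest neighbour interactions it extends to non-invariant correlations. In particular, the series determines the spontaneous magnetization of the 3D Heisenberg model up to an error $e^{-c/T}$. The proof resamples one spin component at a time by a Langevin dynamics, which is then continued to complex temperatures. For invariant observables it applies to finite range ferromagnets and does not use reflection positivity.
\end{abstract}

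\maketitle

\section{Introduction}

Spin wave theory assigns to the correlations of the classical $O(N)$ vector model a formal power series in the temperature $T$. In a finite box this series is asymptotic, by Laplace's method. The thermodynamic limit is harder, because spin waves are massless. In 1981, Bricmont, Fontaine, Lebowitz, Lieb and Spencer \cite{BFLLS} settled the case $N=2$. Giuliani and Ott \cite{GO} then treated every $N$ in dimension $d\ge3$: starting from the infrared bound \cite{FSS}, they proved that, for each fixed $n$, the truncation at order $n$ has an error $O(T^{n+1-\epsilon})$. Their theorem leaves two questions open. First, it does not control the dependence of the error on $n$, and so gives no accuracy beyond powers of $T$. Second, it does not apply in $d=2$, where there is no ordered state to expand around. For $d=2$ and $N\ge3$, Elitzur \cite{Eli} and David \cite{Dav} showed that the coefficients of invariant observables are free of infrared divergences. However, Patrascioiu and Seiler \cite{PS} found that their thermodynamic limit depends on the boundary conditions, and disputed that the usual series describes the infinite volume state. Niedermayer, Niedermaier and Weisz \cite{NNW} argued that it does, under unproved correlation inequalities and remainder bounds; the problem is reviewed in \cite{AS}. In this paper we answer both questions. We prove that the usual series is asymptotic in every dimension $d\ge2$, with a remainder that grows like $n!$ if $d\ge3$ and like $(n!)^2$ if $d=2$, at worst.

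Let us mention the other rigorous results closest to ours. In $d\ge3$, Balaban's renormalization group \cite{Bal,BO} also gives asymptotic expansions, together with the long distance behaviour; we know of no factorial bound obtained from it. In $d=2$, Aru, Garban and Sep\'ulveda \cite{AGS} proved the leading order, namely convergence to the Gaussian free field as $T\to0$, and Garban and de Montgolfier \cite{GdM} developed a local regularity theory for arbitrary Gibbs states. Recent preprints establish exponential decay of correlations in $d=2$ \cite{OAI1,DHY}, and the asymptotics of the mass for $N=4$ \cite{OAI2}. These concern long distances, and we do not use them.

From \cite{GO} we take the idea of treating one transverse component at a time, as the angle of a rotator model in the environment formed by the others. We replace their integration by parts with a coupling. Langevin couplings combined with parabolic regularity are a standard tool for gradient interface models \cite{FS,NS,GOS}. The new point is that the resampling can be continued to complex temperatures and environments, in boxes of side up to $e^{c/T}$ if $d\ge3$ and $e^{c/\sqrt T}$ if $d=2$. Cauchy's estimates then bound all orders at once. We do not prove that the powers of $n!$ are optimal, nor that the series is Borel summable, and we obtain no rate of decay for correlations.

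\subsection{Definition of the model and of the infinite volume states}

Let $d\ge2$ and $N\ge2$. Let $J:\Z^d\setminus\{0\}\to[0,\infty)$ be even, vanish at sup-distance larger than $r_0$, and be positive on the $2d$ unit vectors. The \emph{nearest neighbour model} is the one where $J$ is the indicator of these vectors. The spins $S_x\in\mathbb S^{N-1}$ have the uniform a priori measure and the formal weight
\[
\exp\Big(\beta\sum_{\{x,y\}}J(x-y)\,S_x\cdot S_y\Big),\qquad \beta=1/T .
\]
We write $\mu_\ell$ for the Gibbs measure on the torus $\Lambda_\ell$ of side $\ell>2r_0$. For finite $\Lambda\subset\Z^d$, $\mu^{\rm f}_\Lambda$ is the measure with free boundary conditions, and $\mu^+_\Lambda$ is the one with all exterior spins equal to $\eN=(0,\dots,0,1)$. Let $\calG_T$ consist of all translation invariant Gibbs states at temperature $T$, together with all limit points of $\mu^{\rm f}_\Lambda$ and $\mu_\Lambda^+$ as $\Lambda\uparrow\Z^d$. It contains the limit points of $\mu_\ell$.

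Let $B_r=[-r,r]^d\cap\Z^d$, and let $M_r$ be the average of the spins in $B_r$. In a translation invariant state, $M_r$ has a limit $M_\infty$ in $L^2$. We call a translation invariant Gibbs state \emph{polarized} if $M_\infty$ is almost surely a non-negative multiple of $\eN$. Every ergodic Gibbs state is polarized after a rotation. The state considered in \cite{GO}, obtained by removing a magnetic field, is polarized by \cite[Proposition 1.2]{GO}.

\subsection{Main results}

Write $u_x=(S_x^1,\dots,S_x^{N-1})$. Let $\calA_R$ be the space of bounded measurable real functions $F$ of $(S_x)_{x\in B_R}$ such that
\[
u\mapsto F\big((u_x,\sqrt{1-u_x\cdot u_x})_{x\in B_R}\big)
\]
extends to a bounded holomorphic function on the polydisc $\max_{x,k}|u^k_x|<1/(10N)$. Let $\|F\|_\calA$ be the larger of the sup norms of $F$ and of this extension. For instance, a product of $K$ factors $S_x\cdot S_y$ or $S_x^k$ has norm at most $2^K$. We call $F$ \emph{invariant} if it is unchanged by the global action of $O(N)$. Set
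\[
\gamma=2\quad\text{if }d=2,\qquad\qquad \gamma=1\quad\text{if }d\ge3 .
\]

\begin{theorem}\label{thm:inv}
There is $C=C(d,N,J)$ with the following property. For every $R\ge2$ and every invariant $F\in\calA_R$, there are real numbers $a_i(F)$ such that, for all $n\ge0$, $T>0$ and $\mu\in\calG_T$,
\begin{equation}\label{eq:main}
\Big|\mu(F)-\sum_{i<n}a_i(F)T^i\Big|\le C\|F\|_\calA\big(C(n+\log R)^\gamma\,T\big)^n .
\end{equation}
The same bound holds for $\mu_\ell$, for every $\ell\ge4R+4r_0$, with coefficients $a_i(F,\ell)$. For $\ell\ge CR^5$,
\begin{equation}\label{eq:rate}
|a_i(F,\ell)-a_i(F)|\le C\|F\|_\calA\big(C(i+\log R)^\gamma\big)^i\,\ell^{-1/20}.
\end{equation}
\end{theorem}

Since asymptotic expansions are unique, the $a_i(F,\ell)$ are the coefficients given by Laplace's method on the torus. Thus the limits $T\to0$ and $\ell\to\infty$ commute to all orders. Inserting the two-loop coefficients computed by Hasenfratz \cite{Has} (see also \cite[Eq.~(7)]{PS}), we obtain the formula whose validity was questioned in \cite{PS}.

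\begin{corollary}
For the nearest neighbour model in $d=2$, if $x,y$ are neighbours, then uniformly in $\mu\in\calG_T$,
\[
\mu(S_x\cdot S_y)=1-\frac{N-1}{4}\,T-\frac{N-1}{32}\,T^2+O(T^3).
\]
\end{corollary}

Our second result concerns non-invariant observables. It contains the error bound of \cite[Theorem 1.3]{GO}, including its uniformity in the positions of the spins.

\begin{theorem}\label{thm:ord}
Consider the nearest neighbour model in $d\ge3$. For every $K$ there is $C=C(d,N,K)$ with the following property. If $F$ is a product of at most $K$ spin components $S_x^k$, at arbitrary sites, there are real numbers $a_i$ such that, for all $n\ge0$, $T>0$ and all polarized states $\mu$ at temperature $T$,
\[
\Big|\mu(F)-\sum_{i<n}a_iT^i\Big|\le C^{n+1}\,n!\,T^n .
\]
\end{theorem}

By uniqueness again, these $a_i$ are the coefficients produced by the algorithm of \cite{GO}. Truncating at $n=\lfloor c\beta\rfloor$, with $c$ small, leaves an error $O(e^{-c\beta})$. In particular, any two polarized states agree on $F$ to this precision. In $d=2$, the choice $n=\lfloor c\sqrt\beta\rfloor$ in \eqref{eq:main} leaves an error $O(e^{-c\sqrt\beta})$, for separations $R$ as large as $e^{c\sqrt\beta}$.

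\subsection{Organization of the paper}

Notations are collected in Section \ref{sec:not}. In Section \ref{sec:dyn} we define the resampling dynamics and control it for complex parameters. In Section \ref{sec:apriori} we show that the spins are nearly aligned in exponentially large boxes. In Section \ref{sec:finite} we approximate $\mu_\ell(F)$ by a polynomial in $T$, and in Section \ref{sec:comp} we compare different boundary conditions. Section \ref{sec:proofs} converts these approximations into the two theorems. Appendix \ref{app:tails} contains the large deviation estimates, and Appendix \ref{app:par} the parabolic ones.

\section{Notations}\label{sec:not}

On $\Z^d$, $|x|$ is the sup norm. An \emph{edge} is a pair $b=\{x,y\}$ with $J_b=J(x-y)>0$. Each edge has a fixed orientation, say from $x$ to $y$, and $\nabla_bf=f_y-f_x$. For functions on edges, $\langle\varphi,\varphi'\rangle=\sum_bJ_b\varphi_b\varphi'_b$ and $\|\varphi\|^2=\sum_bJ_b|\varphi_b|^2$. For functions on sites, $\|f\|$ is the $\ell^2$ norm. The adjoint $\nabla^*$ is defined by $\sum_xf_x(\nabla^*\varphi)_x=\langle\nabla f,\varphi\rangle$. The average of $f$ over the torus is $\bar f$, and $\osc f$ is the diameter of the range of $f$. We put $g(L)=(\log L)^{\gamma-1}$.

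The \emph{current} $\mathbf j_b$ is the antisymmetric matrix with entries $j_b^{kl}=S_y^kS_x^l-S_x^kS_y^l$. We use the norm $|\mathbf j|^2=\sum_{k<l}(j^{kl})^2$, which is invariant under rotations.

A measure is \emph{$L$-admissible} if it belongs to $\calG_T$, or is $\mu^{\rm f}_\Lambda$ or $\mu^+_\Lambda$ with $\Lambda\supset B_L$, or is $\mu_\ell$ with $\ell\ge4L$. It then satisfies the DLR equations in $B_{L-r_0}$, and its translate by $z$ is $(L-|z|)$-admissible. The \emph{pinned version} $\mu^0$ of $\mu$ is the law of $(OS_x)_x$, where $S\sim\mu$ and $O$ is uniform among the orthogonal matrices with $OS_0=\eN$. Clearly $\mu^0(F)=\mu(F)$ for invariant $F$.

We denote by $W=(W_x)$ a family of independent standard Brownian motions, and use two standard facts about a real functional $X$ of $W$.
\begin{itemize}
\item[(G1)] If $X$ is odd, and $|X(W+h)-X(W)|\le\kappa(\int\|\dot h\|^2ds)^{1/2}$ for all Cameron--Martin paths $h$, then $\bbP(|X|>\lambda)\le2e^{-\lambda^2/(2\kappa^2)}$ \cite[Chapter 4]{Bog}.
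\item[(G2)] If $X$ is an $L^2$ limit of polynomials in $W$ of degree at most $i$, then $\|X\|_{L^4}\le3^{i/2}\|X\|_{L^2}$ \cite[Chapter 5]{Jan}.
\end{itemize}
Positive constants $c,C$ may change at each occurrence. They depend only on $d,N,J$, unless we say otherwise.

\section{Planar coordinates and the Langevin dynamics}\label{sec:dyn}

\subsection{The Gibbs measure as a rotator model}

Fix $k\in\{1,\dots,N-1\}$. As in \cite{GO}, write
\begin{equation}\label{eq:coord}
S_x^k=\rho_x\sin\theta_x,\quad S^N_x=\rho_x\cos\theta_x,\quad \rho_x=\Big(1-\sum_{l\ne k}(u_x^l)^2\Big)^{1/2},\quad \xi_b=\rho_x\rho_y .
\end{equation}
Given a finite set $D\ni0$, let the angles in $D$ evolve by
\begin{equation}\label{eq:lang}
d\theta_x=-\big(\nabla^*(\xi\sin\nabla\theta)\big)_x\,ds+\sqrt{2T}\,dW_x ,
\end{equation}
all other variables being frozen. Note that $\xi_b\sin\nabla_b\theta=j^{kN}_b$ is a polynomial in the spins. So the evolution of the spins is defined even where $\rho_x=0$, and is continuous in the initial configuration. It commutes with global rotations of the $(k,N)$ plane.

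A \emph{$k$-step} consists of running \eqref{eq:lang} for a time $\tau$. In a \emph{pinned $k$-step}, we afterwards rotate all spins in the $(k,N)$ plane by $-\theta_0(\tau)$. Neither changes $u^l$ for $l\ne k$. A \emph{sweep} is the succession of steps $k=1,\dots,N-1$, with fresh Brownian motions each time.

\begin{lemma}\label{lem:invar}
If $\mu$ satisfies the DLR equations in $D$, then $k$-steps preserve $\mu$, and pinned $k$-steps preserve $\mu^0$.
\end{lemma}

\begin{proof}
Given the frozen variables, the angles in $D$ have density proportional to $\exp(\beta\sum_bJ_b\xi_b\cos\nabla_b\theta)$, which is reversible for \eqref{eq:lang}. This proves the first claim. It also applies to the $O(N)$-average $\hat\mu$ of $\mu$.

Let $f$ be continuous, and let $f_1$ be $f$ composed with the rotation by $-\theta_0$. Let $f_2(S)$ be the expectation of $f_1$ after a $k$-step from $S$. Both $f_1$ and $f_2$ are continuous on $\{\rho_0>0\}$ and invariant under rotations of the plane. The step preserves $\hat\mu$ and $\rho_0$, so they have the same mean under $\hat\mu(\,\cdot\,|\rho_0>1-\eta)$. Conditionally on $S_0=v$, $\hat\mu$ is the image of $\mu^0$ by any orthogonal map sending $\eN$ to $v$. Hence, as $\eta\to0$, the conditioned measure converges to the average of $\mu^0$ over rotations of the plane. This gives $\mu^0(f_2)=\mu^0(f_1)=\mu^0(f)$.
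\end{proof}

\subsection{Linear parabolic estimates}

Let $Q_R=[\tau-R^2,\tau]\times B_R$ and $[w]_R^2=R^{-d-2}\int_{Q_R}|w|^2$, where the integral includes the sum over sites. A continuous $w:Q_R\to\C$ is a \emph{solution in $Q_R$} if, at the sites of $B_{R-r_0}$,
\begin{equation}\label{eq:par}
\partial_sw=-\nabla^*(A\nabla w)
\end{equation}
for some measurable $A_b(s)\in\C$ with $|A-1|\le\epsilon$. The same terminology is used for translated cylinders and on the torus. The number $\epsilon$ is fixed by the next lemma, proved in Appendix \ref{app:par}.

\begin{lemma}\label{lem:par}
There are $\epsilon\in(0,1/2)$ and $R_0$ such that every solution in $Q_R$, $R\ge R_0$, satisfies
\begin{equation}\label{eq:cacc}
\int_{Q_{3R/4}}|\nabla w|^2\le CR^d[w]_R^2 .
\end{equation}
For all $r,R\ge1$, every solution in $Q_R$ satisfies
\begin{equation}\label{eq:holder}
\osc_{Q_r\cap Q_R}w\le C\min(1,r/R)^{1/2}\sup_{Q_R}|w| .
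\end{equation}
Every solution on $[0,\infty)\times\Lambda_\ell$ with $\bar w(0)=0$ satisfies
\begin{equation}\label{eq:decay}
\|w(s)\|_\infty\le C\min(1+s,\ell^2)^{-d/4}e^{-cs/\ell^2}\|w(0)\| .
\end{equation}
\end{lemma}

We also use the energy inequality. Suppose that $\partial_sv=-\nabla^*(A\nabla v+X)+f$ on $\Z^d$ or $\Lambda_\ell$, with $v(0)=0$ and $|A-1|\le1/2$. Multiplying by the conjugate of $v$ and summing gives
\begin{equation}\label{eq:energy}
\sup_{s\le\tau}\|v\|^2+\int_0^\tau\|\nabla v\|^2\le C\int_0^\tau\|X\|^2+C\Big(\int_0^\tau\|f\|\Big)^2 .
\end{equation}

\subsection{The dynamics with complex parameters}

Fix $\epsilon_1>0$ with $\cosh\epsilon_1-1\le\epsilon/4$. For $z\in\C$, let $z^\circ$ be the nearest point of the disc $\{|z|\le\epsilon_1\}$, and set $\sn(z)=z+\sin z^\circ-z^\circ$. Then $\sn$ is odd, real on the real line, and equal to $\sin$ on that disc. Moreover, $\sn(z)-z$ is $\epsilon/4$-Lipschitz. Thus, if $|\xi-1|\le\epsilon/4$, for any $z,z'$ we can write
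\begin{equation}\label{eq:lin}
\xi\,\sn(z)-\xi\,\sn(z')=A\,(z-z'),\qquad |A-1|\le\epsilon .
\end{equation}
For complex $t$ and complex $(\xi_b)$, let $\Theta=\Theta^{\xi,t}$ be the solution on $\Lambda_\ell$ of
\begin{equation}\label{eq:Theta}
\Theta(s)=-\int_0^s\nabla^*\big(\xi\,\sn(\nabla\Theta)\big)\,ds'+\sqrt2\,t\,W(s).
\end{equation}
It is an odd function of $W$. By \eqref{eq:lin}, the difference $v=\Theta(W+h)-\Theta(W)$ solves
\begin{equation}\label{eq:shift}
\partial_sv=-\nabla^*(A\nabla v)+\sqrt2\,t\,\dot h,\qquad v(0)=0 .
\end{equation}

\begin{proposition}\label{prop:complex}
There are $C_1,p_0$ such that the following holds. Let $p\ge p_0$ and $\ell,\tau\le e^p$, and suppose that $\sigma:=C_1\sqrt{Tp\,g(\ell)}\le\epsilon_1$. Let $\xi(\zeta),t(\zeta)$ be deterministic and holomorphic near a closed disc $\mathbb D$ of radius at most $4$, and suppose that on $\mathbb D$
\[
|\xi_b-1|\le\epsilon/4,\qquad |\partial_\zeta\xi_b|\le e^p,\qquad |t|\le4\sqrt T,\qquad|\partial_\zeta t|\le\sqrt T .
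\]
Then, with probability at least $1-e^{-p}$, for all $\zeta\in\mathbb D$,
\begin{equation}\label{eq:good}
\osc_{\Lambda_\ell}\Theta(s)\le\sigma\quad(s\le\tau),\qquad \|\Theta(s)\|_\infty\le\sigma\quad(s\le\min(\tau,\ell^2)).
\end{equation}
On this event $\Theta_x(s)$ is holomorphic in $\zeta$ inside $\mathbb D$.
\end{proposition}

\begin{proof}
Let $\Phi=\Theta-\bar\Theta$, and note that $\bar\Theta=\sqrt2\,t\bar W$. First fix $\zeta,x,s$. The square of the factor multiplying $\|w(0)\|$ in \eqref{eq:decay} has integral at most $Cg(\ell)$ over $s\ge0$. Duhamel's formula for \eqref{eq:shift} and the Cauchy--Schwarz inequality therefore give
\[
|v_x(s)-\bar v(s)|\le C\sqrt{Tg(\ell)}\Big(\int\|\dot h\|^2\Big)^{1/2}.
\]
By (G1), applied to the real and imaginary parts,
\[
\bbP\big(|\Phi_x(s)|>C_2\sqrt{Tp\,g(\ell)}\big)\le4e^{-cC_2^2p}.
\]
Let $\mathcal N$ be an $e^{-(d+3)p}$-net of $\mathbb D$ with at most $e^{Cp}$ points. If $C_2$ is large, a union bound shows that the following hold together with probability at least $1-e^{-p}$:
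\begin{itemize}
\item $|\Phi_x(n)|\le C_2\sqrt{Tp\,g(\ell)}$ for all $\zeta\in\mathcal N$, all $x$ and all integers $n\le\tau$;
\item $|W_x(s)-W_x(n)|\le C_2\sqrt p$ for the same $x,n$ and all $s\in[n,n+1]$;
\item $|\bar W(s)|\le C_2\sqrt p$ for all $s\le\ell^2$.
\end{itemize}
The drift in \eqref{eq:Theta} is bounded by $C\|\Phi\|_\infty$. So Gronwall's lemma on unit intervals extends the first bound to all $s\le\tau$, with a larger constant.

It remains to pass from $\mathcal N$ to $\mathbb D$. Put $Y=\Theta-\sqrt2\,tW$ and $\mathsf w=\sup_{s\le\tau}\|W(s)\|$, so that $\mathsf w\le CC_2\sqrt p\,e^{(d/2+1)p}$. By \eqref{eq:lin} with $z'=0$, we can apply \eqref{eq:energy} to $Y$, with $X=\sqrt2\,tA\nabla W$. This gives $\int_0^\tau\|\nabla\Theta\|^2\le CT\tau\mathsf w^2$. For a second parameter $\zeta'$, apply \eqref{eq:energy} to $Y-Y'$, with
\[
X=\sqrt2\,(t-t')A\nabla W+(\xi-\xi')\,\sn(\nabla\Theta').
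\]
We obtain $\|\Theta(s)-\Theta'(s)\|\le C\sqrt{T(1+\tau)}\,\mathsf w\,e^p|\zeta-\zeta'|$. This is at most $CC_2\sqrt{Tp}$ when $|\zeta-\zeta'|\le e^{-(d+3)p}$. Hence \eqref{eq:good} holds for a suitable $C_1$.

On this event $|\nabla\Theta|\le\epsilon_1$, so $\sn$ can be replaced by $\sin$. Then $Y$ solves an ordinary differential equation that is holomorphic in $(Y,\zeta)$, which proves the last claim.
\end{proof}

We compare $\Theta$ with the true dynamics in two settings. In both, $t=\sqrt T$, and \eqref{eq:lang} and \eqref{eq:Theta} use the same Brownian motions on $D$.
\begin{itemize}
\item[(I)] $L>r_0$, $D=B_{L-r_0}$, $\tau=L^2$ and $\ell=4L$. Initially $|S_x-\eN|\le\delta$ on $B_L$. In \eqref{eq:Theta}, $\xi$ is given by \eqref{eq:coord} on the edges contained in $B_L$, and is $1$ elsewhere.
\item[(II)] $D=\Lambda_\ell$ and $\tau$ is arbitrary. Initially $|S_x-\eN|\le\delta$ everywhere, and $\xi$ is given by \eqref{eq:coord}.
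\end{itemize}
In both cases $|\xi-1|\le\delta^2$, and we choose the initial angles with $|\theta_x|\le2\delta$.

\begin{lemma}\label{lem:real}
Let $\delta$ be small enough, and suppose that \eqref{eq:good} holds with $\sigma\le\delta$. Then $w=\theta-\Theta$ is a solution in $Q_L$ in case (I), and on $[0,\tau]\times\Lambda_\ell$ in case (II). Moreover
\[
|w|\le3\delta,\qquad |A-1|\le C\delta^2,\qquad A\nabla w=\xi\sin\nabla\theta-\xi\sin\nabla\Theta .
\]
\end{lemma}

\begin{proof}
Replace $\sin$ by $\sn$ in \eqref{eq:lang}. The noise cancels in $w$, so $w$ solves \eqref{eq:par} in $D$, with $A$ real and positive. Its initial values, and in case (I) its values on $B_L\setminus D$, are bounded by $2\delta+\sigma$. The maximum principle gives $|w|\le3\delta$. Thus $|\nabla\theta|\le7\delta\le\epsilon_1$, and the replacement had no effect. Finally, $A$ is $\xi$ times an average of $\cos$ over a subinterval of $[-7\delta,7\delta]$.
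\end{proof}

\section{A priori bounds}\label{sec:apriori}

\subsection{Large deviation estimates}

The next two lemmas are proved in Appendix \ref{app:tails}. The second is needed only for Theorem \ref{thm:ord}, and is the only place where reflection positivity enters.

\begin{lemma}\label{lem:tails}
Let $\mu$ be $L$-admissible, let $\varphi$ be a real function on the edges contained in $B_L$, and let $\{x,y\}$ be such an edge. For all $\lambda>0$,
\[
\mu\big(|\langle\varphi,\mathbf j\rangle|>\lambda\|\varphi\|\big)+\mu\big(|S_x-S_y|>\lambda\big)\le Ce^{-c\beta\lambda^2}.
\]
For $\mu_\ell$, all edges of the torus are allowed.
\end{lemma}

\begin{lemma}\label{lem:IR}
In the nearest neighbour model with $d\ge3$, every translation invariant Gibbs state satisfies $\mu(|M_r-M_\infty|^2)\le CTr^{2-d}$ for all integers $r\ge1$.
\end{lemma}

\subsection{Alignment in exponentially large boxes}

\begin{proposition}\label{prop:align}
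For every $\delta>0$ there is $c_\delta>0$ such that the following holds. If $L\ge2$, $p\ge\log L$ and $Tp\,g(L)\le c_\delta$, then every $8L$-admissible $\mu$ satisfies
\[
\mu\Big(\max_{x\in B_L}|S_x-S_0|>\delta\Big)\le e^{-p}.
\]
The same holds for $\mu_\ell$, with $L=\ell$ and the maximum taken over the whole torus.
\end{proposition}

\begin{proof}
We may assume that $\delta$ is small. Let $q(R)$ be the supremum of $\mu(\max_{B_R}|S_x-S_0|>\delta)$ over all $4R$-admissible $\mu$. Put $\bar p=C_3p$, with $C_3$ large. We claim that there is a constant $R_*$, a power of $2$, such that for all powers of two $R\in[R_*,L]$,
\begin{equation}\label{eq:rec}
q(2R)\le Cq(R)+CR^de^{-\bar p},
\end{equation}
with $C$ independent of $C_3$, provided $c_\delta$ is small. For $R\le R_*$, Lemma \ref{lem:tails} gives $q(R)\le Ce^{-c\beta\delta^2}\le Ce^{-\bar p}$. So \eqref{eq:rec} implies $q(R)\le L^Ce^{-\bar p}\le e^{-p}$ for the power of two $R\in[L,2L)$, which is the first assertion. The second follows by covering the torus with a bounded number of boxes of radius $\lfloor\ell/32\rfloor$, or directly from Lemma \ref{lem:tails} if $\ell$ is bounded.

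To prove \eqref{eq:rec}, let $\mu$ be $8R$-admissible and $S\sim\mu^0$. Using the boxes $z+B_R$ with $z\in R\Z^d\cap B_{3R}$, we see that $|S_x-\eN|\le4\delta$ on $B_{4R}$, except with probability $7^dq(R)$. On this event we are in setting (I), with $4R$ and $4\delta$ in place of $L$ and $\delta$. Perform a $k$-step. By Proposition \ref{prop:complex}, with constant parameters and exponent $\bar p$, Lemma \ref{lem:real} applies except with probability $e^{-\bar p}$. We will show that $w=\theta-\Theta$ has a small oscillation, by expressing its gradient through the current.

Let $\kappa$ be a large power of $2$, and $r=R/\kappa\ge1$. For $z\in B_{2R}$, let $\hat w(z)$ be the average of $w$ over $[\tau-r^2,\tau]\times(z+B_r)$. By \eqref{eq:holder},
\[
|w_z(\tau)-\hat w(z)|\le C\kappa^{-1/2}\delta .
\]
Join $0$ to $z$ by at most $d$ segments parallel to the axes, and average the translates of this path by the vectors of $B_r$. This defines a function $\varphi$ on the edges in $B_{3R}$, with $|\varphi_b|\le Cr^{1-d}$ and $\sum_b|\varphi_b|\le CR$. Hence $\|\varphi\|^2\le C\kappa r^{2-d}\le C\kappa$. Writing $\operatorname{Av}$ for the average over $s\in[\tau-r^2,\tau]$, we have
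\[
\begin{split}
\hat w(z)-\hat w(0)&=\operatorname{Av}\langle\varphi,\nabla w\rangle\\
&=\operatorname{Av}\langle\varphi,j^{kN}\rangle-\operatorname{Av}\langle\varphi,\xi\,\sn(\nabla\Theta)\rangle-\operatorname{Av}\langle\varphi,(A-1)\nabla w\rangle .
\end{split}
\]
We bound the three terms in turn.

By Lemma \ref{lem:invar}, at each time $|\langle\varphi,\mathbf j\rangle|$ has the same law as under $\mu$. Lemma \ref{lem:tails} and Minkowski's inequality bound the $L^{\bar p}$ norm of the first term by $C\sqrt{T\bar p}\,\|\varphi\|$. So this term is at most $C_\kappa\sqrt{T\bar p}$, except with probability $e^{-\bar p}$.

Given the initial configuration, the second term is odd in $W$. By \eqref{eq:shift} and \eqref{eq:energy}, it satisfies the hypothesis of (G1) with constant $C\|\varphi\|r^{-1}\sqrt{T\tau}\le C_\kappa\sqrt T$. So it obeys the same bound as the first.

By \eqref{eq:cacc}, the third term is at most $C\delta^2\|\varphi\|(r^{-2}R^d\delta^2)^{1/2}\le C_\kappa\delta^3$.

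Thus, except with probability $7^dq(R)+CR^de^{-\bar p}$, for all $z\in B_{2R}$,
\[
|\theta_z(\tau)-\theta_0(\tau)|\le\sigma+C\kappa^{-1/2}\delta+C_\kappa\big(\delta^3+\sqrt{T\bar p}\big).
\]
Choosing first $\kappa$ large, then $\delta$ small, and then $c_\delta$ small, we make this at most $\delta/(2N)$. The pinned step preserves $\mu^0$. So under $\mu^0$ we have $|u^k_z|\le\delta/(2N)$ on $B_{2R}$, with the same exceptional probability. These bounds for all $k$, together with $|S_z-\eN|\le4\delta$, imply $|S_z-\eN|\le\delta$. This proves \eqref{eq:rec}.
\end{proof}

From now on $\delta$ is a fixed small constant, depending only on $d,N,J$.

\section{The expansion in finite volume}\label{sec:finite}

\begin{proposition}\label{prop:finite}
There is $m_*$ such that the following holds. Let $F\in\calA_R$ be invariant with $\|F\|_\calA\le1$, let $\ell\ge4R+4r_0$, and let $m\ge\max(m_*,\log\ell)$ be an integer. There is a real polynomial $P$ of degree less than $m$ such that
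\[
|\mu_\ell(F)-P(T)|\le Ce^{-m}\qquad\text{for }0<T\le cm^{-\gamma},
\]
and $|P(z)|\le4$ for complex $|z|\le2cm^{-\gamma}$.
\end{proposition}

\begin{proof}
Put $p=10m$ and $\tau=C_4\ell^2p$, with $C_4$ large. Then $\ell,\tau\le e^p$ for $m_*$ large, and $\sigma\le\delta$ for $c$ small. Starting from $S^{(0)}\sim\mu_\ell^0$, perform $m$ sweeps of pinned steps with $D=\Lambda_\ell$. This gives configurations $S^{(n)}$, $n\le n_*=(N-1)m$, all with law $\mu_\ell^0$. By Proposition \ref{prop:align}, each is uniformly $\delta$-close to $\eN$, except with probability $e^{-p}$.

Consider the $n$-th step, of type $k$. If Lemma \ref{lem:real} applies to it, the new component is
\begin{equation}\label{eq:step}
u^k_x=\rho_x\sin\big(\Theta_x(\tau)-\Theta_0(\tau)\big)+E_{n,x},\qquad |E_{n,x}|\le\osc w(\tau)\le\delta e^{-p}.
\end{equation}
The last inequality follows from \eqref{eq:decay}, applied to $w-\bar w$, and the choice of $\tau$.

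\subsubsection*{Continuation to complex temperatures}
We construct functions $u^{(n)}(\zeta)$, holomorphic in the disc $|\zeta|<4-2n/n_*$, with all components bounded by $4\delta$. At $\zeta=1$ they will equal the transverse components of $S^{(n)}$. Start with $u^{(0)}(\zeta)=\zeta u^{(0)}$. Given $u^{(n-1)}(\zeta)$, define $\rho(\zeta)$ and $\xi(\zeta)$ by \eqref{eq:coord}, and set $t(\zeta)=\zeta\sqrt T$. Keep the components $l\ne k$, and replace the $k$-th by
\begin{equation}\label{eq:cstep}
\rho_x(\zeta)\sin\big(\Theta_x(\tau)-\Theta_0(\tau)\big)+\zeta^{2m}E_{n,x},\qquad \Theta=\Theta^{\xi(\zeta),t(\zeta)} .
\end{equation}
Here $|\xi(\zeta)-1|\le C\delta^2\le\epsilon/4$. Cauchy's estimate gives $|\partial_\zeta\xi|\le n_*\le e^p$ on the closed disc of radius $4-2n/n_*$. These functions are independent of the noise of step $n$, so Proposition \ref{prop:complex} applies conditionally on the past. On its event, taking $\zeta=1$ shows that \eqref{eq:step} holds. Also, \eqref{eq:cstep} is holomorphic and bounded by $2\sigma+4^{2m}\delta e^{-p}\le4\delta$.

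The whole construction therefore succeeds, with every $S^{(n)}$ being $\delta$-close to $\eN$, on an event $\calE$ with
\[
\bbP(\calE^c)\le(2n_*+1)e^{-p}\le e^{-9m}.
\]
On $\calE$, the function $f(\zeta)=F(u^{(n_*)}(\zeta))$ is holomorphic and bounded by $1$ in $|\zeta|<2$, and $f(1)=F(S^{(n_*)})$.

\subsubsection*{The Taylor coefficients}
Since $\Theta=0$ when $t=0$, every $u^{(n)}(\zeta)$ vanishes at $\zeta=0$. The Taylor coefficients of $\Theta$ in $\zeta$ are determined recursively by \eqref{eq:Theta}, with $\sin$ in place of $\sn$. Each solves a linear heat equation whose source is the noise, or a polynomial in earlier coefficients and in those of $\xi$.

Run the recursion \eqref{eq:cstep} on formal power series, starting from $u^{(0)}=0$ and omitting the terms $E_{n,x}$. Then $\zeta$, $T$ and the noises enter only through $\zeta\sqrt T\,W$. The resulting series for $F$ is thus $\sum_i\zeta^iT^{i/2}F_i$. Here $F_i$ is real, is independent of $T$, and is a finite sum of time integrals of homogeneous polynomials of degree $i$ in the Brownian motions. In particular (G2) applies to $F_i$, and $\bbE F_i=0$ for odd $i$.

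Suppose that two inputs of a step vanish at $\zeta=0$ and differ by $O(\zeta^i)$. Since $\rho$ depends on their squares, the corresponding $\rho$ and $\xi$ differ by $O(\zeta^{i+1})$. In \eqref{eq:Theta} and \eqref{eq:cstep}, these multiply quantities of order $\zeta$. So the new components differ by $O(\zeta^{i+2})+O(\zeta^{2m})$. Each sweep renews all components. After $m$ sweeps we conclude that, on $\calE$,
\[
f(\zeta)=\sum_{i<2m}\zeta^iT^{i/2}F_i+O(\zeta^{2m}).
\]
Cauchy's estimates now give, on $\calE$,
\begin{equation}\label{eq:cauchy}
T^{i/2}|F_i|\le2^{-i}\quad(i<2m),\qquad \Big|F(S^{(n_*)})-\sum_{i<2m}T^{i/2}F_i\Big|\le2\cdot4^{-m}.
\end{equation}

\subsubsection*{Taking expectations}
By H\"older's inequality and (G2), for $i<2m$,
\[
\|F_i\mathbf 1_{\calE^c}\|_{L^2}\le3^me^{-9m/4}\|F_i\|_{L^2}\le\tfrac12\|F_i\|_{L^2}.
\]
With \eqref{eq:cauchy}, this implies $T^{i/2}\|F_i\|_{L^2}\le2^{1-i}$, and so $T^{i/2}\bbE(|F_i|\mathbf 1_{\calE^c})\le2^{1-i}e^{-4m}$. Hence $P(T)=\sum_{i<m}T^i\,\bbE F_{2i}$ satisfies the first claim. The bound $T^i|\bbE F_{2i}|\le2\cdot4^{-i}$, taken at $T=cm^{-\gamma}$, gives the second.
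\end{proof}

\section{Dependence on the boundary conditions}\label{sec:comp}

\subsection{A contracting coupling}

In this section the steps are those of setting (I). Fix $0\le r\le L$ and $\eta\ge0$. A configuration is \emph{good} if $|S_x-\eN|\le\delta$ on $B_L$ and the average of $u$ over $B_r$ has norm at most $\eta$. Set $\omega_x=(1+r+|x|)^{1/4}$.

\begin{lemma}\label{lem:couple}
Let $L$ be large and $T(\log L)^\gamma\le c$. Let $\nu,\nu'$ be two laws, both preserved by all $k$-steps, or both by all pinned $k$-steps. Suppose that each gives probability at least $1-q$ to the good configurations. Apply $\lceil\log L\rceil$ sweeps to independent samples of $\nu$ and $\nu'$, using the same Brownian motions for both. With probability at least $1-C(q+L^{-2})\log L$, the final configurations are good and satisfy
\[
|u_x-u'_x|\le C\omega_x\big(\eta/\omega_0+L^{-1/4}\big),\qquad x\in B_L .
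\]
\end{lemma}

\begin{proof}
All configurations that occur are good, except with probability $Cq\log L$. Consider a $k$-step starting from two good configurations, and put
\[
\calD=\max_{l}\max_{x\in B_L}|u^l_x-u_x'^l|/\omega_x .
\]
Then $|\rho_x-\rho'_x|\le C\delta\calD\omega_x$. We use Proposition \ref{prop:complex} with $p=3\log L$, so that $\sigma\le\delta$. The constants $C$ in the estimate of one step do not depend on $\delta$.

We pass from $\xi'$ to $\xi$ one dyadic shell at a time. Let $R_i=2^i(1+r)$, and let $I\ge1$ be the first index with $R_I\ge L$. Put $\xi^0=\xi'$. For $1\le i\le I$, let $\xi^i$ equal $\xi$ on the edges contained in $B_{R_i}\cap B_L$, and $\xi'$ elsewhere. Then $\xi^I=\xi$, and
\[
\Delta_i:=\|\xi^i-\xi^{i-1}\|_\infty\le\min\big(\delta^2,\ C\delta\calD R_i^{1/4}\big).
\]
Let $w^i=\Theta^{\xi^i,\sqrt T}-\Theta^{\xi^{i-1},\sqrt T}$. If $\Delta_i\ne0$, apply Proposition \ref{prop:complex} to the family
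\[
\xi^{i-1}+\zeta\,\frac{\epsilon}{8\Delta_i}(\xi^i-\xi^{i-1}),\qquad|\zeta|\le1 .
\]
It passes through $\xi^i$ at $\zeta=8\Delta_i/\epsilon<1$. Schwarz's lemma gives
\[
\sup_{s\le\tau}\|w^i(s)\|_\infty\le C\sigma\Delta_i\le C\delta^2\calD R_i^{1/4}.
\]
Apply the proposition also to the constant families $\xi$ and $\xi'$, so that Lemma \ref{lem:real} holds for both configurations. The total exceptional probability for this step is at most $(I+2)e^{-p}\le CL^{-2}$.

For $i\ge2$, the couplings $\xi^i$ and $\xi^{i-1}$ agree in $B_{R_{i-1}}$, so $w^i$ is a solution in $Q_{R_{i-1}}$. Now write
\[
\theta-\theta'=(\theta-\Theta^{\xi,\sqrt T})+\sum_{i=1}^Iw^i-(\theta'-\Theta^{\xi',\sqrt T}).
\]
Apply \eqref{eq:holder} to each term except $w^1$, for which the sup bound suffices. For $R\ge1+r$ we obtain
\[
\begin{split}
\osc_{B_R\cap B_L}(\theta-\theta')(\tau)&\le C\min(1,R/L)^{1/2}+C\delta^2\calD\sum_iR_i^{1/4}\min(1,R/R_i)^{1/2}\\
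&\le CR^{1/4}\Xi,\qquad\text{where }\Xi=L^{-1/4}+\delta^2\calD .
\end{split}
\]
Let $\vartheta,\vartheta'$ be the angles at the end of the step. They differ from $\theta(\tau),\theta'(\tau)$ by constants, and are bounded by $8\delta$. For some $\chi_x\in[1/2,1]$, the new components satisfy
\[
u_x^k-u_x'^k=(\rho_x-\rho'_x)\sin\vartheta_x+\chi_x(\vartheta_x-\vartheta_x')=\chi_x(\vartheta_0-\vartheta'_0)+O(\omega_x\Xi).
\]
If the new configurations are good, averaging over $B_r$ yields $|\vartheta_0-\vartheta'_0|\le4\eta+C\omega_0\Xi$. Therefore
\[
\max_{x\in B_L}|u_x^k-u_x'^k|/\omega_x\le C\delta^2\calD+C\big(\eta/\omega_0+L^{-1/4}\big).
\]
We take $\delta$ so small that $C\delta^2\le1/2$. Each sweep then at least halves the excess of $\calD$ over $2C(\eta/\omega_0+L^{-1/4})$. Initially $\calD\le1$, and $2^{-\log L}\le L^{-1/4}$, so the lemma follows.
\end{proof}

\subsection{Comparison of expectations}

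By Cauchy's estimate on complex lines, any $F\in\calA_R$ satisfies
\begin{equation}\label{eq:lip}
|F(S)-F(S')|\le C\|F\|_\calA\max_{x\in B_R}|u_x-u'_x|
\end{equation}
if $S$ and $S'$ are $\delta$-close to $\eN$ on $B_R$.

\begin{proposition}\label{prop:comp}
{\rm(a)} Let $L\ge R\ge1$, with $L$ large and $T(\log L)^\gamma\le c$. If $\mu,\mu'$ are $8L$-admissible and $F\in\calA_R$ is invariant, then
\[
|\mu(F)-\mu'(F)|\le C\|F\|_\calA(R/L)^{1/4}.
\]
{\rm(b)} Consider the nearest neighbour model in $d\ge3$. Let $r$ be a large integer with $T\log r\le c$, and let $\mu,\mu'$ be polarized. Let $F\in\calA_r$, and let $H$ depend only on the spins outside $B_{r^2}$, with $|H|\le1$. Then
\[
|\mu(FH)-\mu'(F)\mu(H)|\le C\|F\|_\calA\,r^{-1/4}.
\]
\end{proposition}

\begin{proof}
For (a), apply Lemma \ref{lem:couple} to the pinned versions of $\mu$ and $\mu'$, with $r=\eta=0$. By Proposition \ref{prop:align} we can take $q=L^{-2}$. Conclude with \eqref{eq:lip}.

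For (b), take $L=r^2$ and $\eta=r^{-1/4}$. By Lemma \ref{lem:IR} and Proposition \ref{prop:align}, under either state,
\begin{equation}\label{eq:anchor}
|M_r-M_\infty|\le\eta\quad\text{and}\quad\max_{B_L}|S_x-S_0|\le\delta/10,
\end{equation}
except with probability $q\le Cr^{-1/2}$. Since $M_\infty$ is a non-negative multiple of $\eN$, \eqref{eq:anchor} implies that $S$ is good. Apply Lemma \ref{lem:couple} with unpinned steps. By \eqref{eq:lip}, the final configurations satisfy $\bbE|F(S)-F(S')|\le C\|F\|_\calA r^{-1/4}$. The steps do not change $H(S)$, and $S'$ is independent of the initial value of $S$. Hence $\bbE[F(S')H(S)]=\mu'(F)\mu(H)$, while $\bbE[F(S)H(S)]=\mu(FH)$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{From polynomial approximation to factorial bounds}

The polynomials constructed above depend on $m$. The following lemma, in the spirit of Bernstein's inverse theorems in approximation theory, extracts a single series from them. We use V.~A.~Markov's inequality \cite{Riv}: a real polynomial $U$ of degree at most $n$ satisfies
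\begin{equation}\label{eq:markov}
\sup_{[0,s]}\frac{|U^{(i)}|}{i!}\le\frac{(4n^2/s)^i}{(2i)!}\sup_{[0,s]}|U| .
\end{equation}

\begin{lemma}\label{lem:gevrey}
Let $\Gamma\ge1$, $m_0\ge1$, $T_m=1/(\Gamma m^\gamma)$ and $f:(0,\infty)\to[-\Gamma,\Gamma]$. Let $P_m$, $m\ge m_0$, be real polynomials of degree at most $\Gamma m$, with $|f-P_m|\le\Gamma e^{-m}$ on $(0,T_m]$. Suppose that $|P_{m_0}(z)|\le\Gamma$ for complex $|z|\le2T_{m_0}$. Then the coefficient $a_{m,i}$ of $T^i$ in $P_m$ has a limit $a_i$ as $m\to\infty$, and
\[
|a_{m,i}-a_i|\le C\big(C(i+m_0)^\gamma\big)^ie^{-m/4},\qquad
\Big|f(T)-\sum_{i<n}a_iT^i\Big|\le C\big(C(n+m_0)^\gamma T\big)^n,
\]
for all $i,n\ge0$ and $T>0$. Here $C$ depends only on $\Gamma$.
\end{lemma}

\begin{proof}
Put $P_{m_0-1}=0$ and $U_m=P_m-P_{m-1}$. Let $\lambda_{m_0}=1$, and $\lambda_m=e^{-m/2}$ for $m>m_0$. We claim that
\begin{equation}\label{eq:U}
\sup_{[0,T_m]}|U_m^{(i)}|/i!\le C\lambda_m(C/T_m)^i .
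\end{equation}
For $m=m_0$ this is Cauchy's estimate. For $m>m_0$ it follows from \eqref{eq:markov}, because $|U_m|\le4\Gamma e^{-m}$ on $[0,T_m]$ and $(m/2)^{2i}/(2i)!\le e^{m/2}$. Summing \eqref{eq:U} over $m$, and using $\sum_me^{-m/4}m^{\gamma i}\le C(Ci)^{\gamma i}$, gives the first assertion.

Fix $T$ and $n$, and set
\[
V_m=U_m(T)\mathbf 1_{T\le T_m}-\sum_{i<n}U_m^{(i)}(0)\,T^i/i! .
\]
Then $|V_m|\le C\lambda_m(CT/T_m)^n$. This follows from \eqref{eq:U}, by Taylor's formula if $T\le T_m$, and term by term otherwise. Let $\bar m$ be the least $m\ge m_0$ with $T>T_m$. We have
\[
f(T)-\sum_{i<n}a_iT^i=\big(f(T)-P_{\bar m-1}(T)\big)+\sum_{m\ge m_0}V_m .
\]
The first term is at most $C\lambda_{\bar m}\le C\lambda_{\bar m}(T/T_{\bar m})^n$ in absolute value. Since $\sum_m\lambda_mm^{\gamma n}\le C(C(n+m_0))^{\gamma n}$, the second assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inv}}

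Assume $\|F\|_\calA=1$. Let $m_0$ be the larger of $\lceil\log R\rceil$ and a large constant, so that $m_0\le C\log R$. For $m\ge m_0$, put $L_m=\lceil e^{5m}\rceil$ and $\ell_m=32L_m$. Then $\log\ell_m\le6m$.

Let $f(T)=\mu_\ell(F)$, or let $\ell=\infty$ and $f(T)=\mu_T(F)$ for an arbitrary choice of states $\mu_T\in\calG_T$. Let $P_m$ be the polynomial of Proposition \ref{prop:finite} for the torus of side $\min(\ell,\ell_m)$, with $6m$ in place of $m$. If $\ell\ge\ell_m$ and $T\le cm^{-\gamma}$, Proposition \ref{prop:comp}(a) gives
\[
|f(T)-\mu_{\ell_m}(F)|\le C(R/L_m)^{1/4}\le Ce^{-m}.
\]
So in all cases $|f(T)-P_m(T)|\le Ce^{-m}$ for $T\le cm^{-\gamma}$. Lemma \ref{lem:gevrey} applies with $\Gamma=\Gamma(d,N,J)$, and gives \eqref{eq:main}. The coefficients do not depend on the choice of $\mu_T$, because the $P_m$ do not.

Finally, let $\ell\ge CR^5\ge\ell_{m_0}$, and take the largest $m$ with $\ell_m\le\ell$. The polynomial $P_m$ is the same for $\ell$ and for $\infty$, and $e^{-m/4}\le C\ell^{-1/20}$. So \eqref{eq:rate} follows from the first assertion of Lemma \ref{lem:gevrey}. \qed

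\subsection{Proof of Theorem \ref{thm:ord}}

Constants may now depend on $K$. Fix a large integer $m$, let $T\le c/m$, and let $\mu$ be polarized.

\subsubsection*{Splitting into clusters}
Among the numbers $r=\lceil e^{4m}\rceil^{3^i}$, $0\le i\le K^2$, there is one such that no two sites of $F$ are at a distance in $(r,r^3]$. It satisfies $4m\le\log r\le Cm$. Being at distance at most $r$ is then an equivalence relation on these sites. Its classes give a factorization $F=\prod_\alpha F_\alpha$, which does not depend on $T$ or $\mu$.

Let $\bar F_\alpha$ be the average of $F_\alpha$ over the group $O(N-1)$ fixing $\eN$, and let $\mu'$ be the corresponding average of $\mu$. Then $\mu'$ is polarized and $\mu'(F_\alpha)=\mu(\bar F_\alpha)$. Apply Proposition \ref{prop:comp}(b) to each class in turn, centred at one of its sites. This gives
\begin{equation}\label{eq:factor}
\mu(F)=\prod_\alpha\mu(\bar F_\alpha)+O(e^{-m}).
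\end{equation}

\subsubsection*{Reduction to invariant observables}
Translate $\bar F_\alpha$ so that its sites lie in $B_r$. If $M_r\ne0$, put $v=M_r/|M_r|$ and $\tilde F_\alpha(S)=\bar F_\alpha(OS)$, where $O$ is any orthogonal matrix with $Ov=\eN$. If $M_r=0$, put $\tilde F_\alpha=0$. The choice of $O$ is irrelevant, and $\tilde F_\alpha$ is invariant. For $v\ne-\eN$ we may take
\[
Oy=y-\frac{y\cdot(v+\eN)}{1+v^N}(v+\eN)+2(y\cdot v)\,\eN ,\qquad v=\frac{M_r}{\sqrt{M_r\cdot M_r}} .
\]
These expressions are holomorphic and bounded on the polydisc in the definition of $\calA_r$. Thus $\|\tilde F_\alpha\|_\calA\le C$. On the event \eqref{eq:anchor} we have $|v-\eN|\le Cr^{-1/4}$, so $O$ is within $Cr^{-1/4}$ of the identity. Hence $\mu(\bar F_\alpha)=\mu(\tilde F_\alpha)+O(e^{-m})$.

Now use Theorem \ref{thm:inv} with $R=r$ and $n=m$. Since $\log r\le Cm$ and $T\le c/m$ with $c$ small,
\[
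\mu(\tilde F_\alpha)=\sum_{i<m}a_i(\tilde F_\alpha)T^i+O(e^{-m}).
\]
By \eqref{eq:factor}, the product $P_m$ of these polynomials approximates $\mu(F)$ within $Ce^{-m}$, and its degree is at most $Km$. For the finitely many smaller values of $m$, including $m=1$, take $P_m=0$. Lemma \ref{lem:gevrey} applies with $m_0=1$ and $\Gamma=\Gamma(d,N,K)$. Since $(n+1)^n\le C^nn!$, the theorem follows. \qed

\appendix

\section{Proof of Lemmas \ref{lem:tails} and \ref{lem:IR}}\label{app:tails}

\subsection{Finite graphs}

Consider the model with free boundary conditions and non-negative couplings on any finite graph. Use polar coordinates in the plane $(k,l)$, as in \eqref{eq:coord}. Put $j_b=j_b^{kl}=\xi_b\sin\nabla_b\theta$ and $e_b=e_b^{kl}=\xi_b\cos\nabla_b\theta$.

The Fourier coefficients of $\theta\mapsto e^{\lambda\cos\theta}$ are non-negative for $\lambda\ge0$. So, given the other components, replacing each $\nabla_b\theta$ by $\nabla_b\theta-\alpha_b$ cannot increase the partition function. This classical observation reads
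\[
\mu\Big(\exp\Big[\beta\sum_bJ_b\big(j_b\sin\alpha_b-e_b(1-\cos\alpha_b)\big)\Big]\Big)\le1 .
\]
If $|\varphi_b|\le1$, choose $\alpha_b=\arcsin\varphi_b$. Then $1-\cos\alpha_b\le\varphi_b^2$, and
\begin{equation}\label{eq:dom}
\mu\big(e^{\beta\langle\varphi,j\rangle}\big)\le e^{\beta\|\varphi\|^2}.
\end{equation}
This extends to all real $\varphi$ by truncating at $\pm1$, since $|j_b|\le1$ and $|\varphi_b|\le\varphi_b^2$ wherever $|\varphi_b|>1$. Choosing instead $\alpha_b=\pi$ on a set $I$ of edges, and $0$ elsewhere, gives $\mu(\exp[-2\beta\sum_{b\in I}J_be_b])\le1$.

By Chebyshev's inequality, if the $\varphi^i$, $i\in I$, have norm one and disjoint supports, then
\begin{equation}\label{eq:joint}
\mu\Big(\bigcap_{i\in I}\{\langle\varphi^i,j\rangle>\lambda\}\Big)\le e^{-\beta\lambda^2|I|/4}.
\end{equation}
Likewise, for any set $I$ of lattice edges,
\begin{equation}\label{eq:joint2}
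\mu\Big(\bigcap_{b\in I}\{e_b<-\tfrac1{2N}\}\Big)\le e^{-c\beta|I|}.
\end{equation}
The case $|I|=1$ implies Lemma \ref{lem:tails} for this model. The bound on the current is immediate. If $S_x\cdot S_y\ge-1/2$, then $|S_x-S_y|\le2|\mathbf j_b|$. Otherwise some $e^{kl}_b$ is below $-1/N$, because $\sum_{k<l}e_b^{kl}=(N-1)S_x\cdot S_y$.

This covers $\mu^{\rm f}_\Lambda$ and $\mu_\ell$. It also covers $\mu_\Lambda^+$: the events in the lemma are invariant, so we may merge the exterior into one vertex and release its spin. The events are open, so the bounds pass to limit points.

\subsection{Translation invariant states}

We use a large deviation argument in the spirit of \cite{BK}. Let $\mu$ be a translation invariant Gibbs state, and $E$ a local event. Let $E_i$ be the translates of $E$ by a sublattice sparse enough to make their supports disjoint. Identify $\Lambda_\ell$ with a cube, which contains $n_\ell\ge c_E\ell^d$ of these supports. Suppose that $\mu_\ell(\bigcap_{i\in I}E_i)\le q^{|I|}$ for every set $I$ of them and all large even $\ell$. We claim that $\mu(E)\le2q$.

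Let $X$ count the $E_i$ in the cube that occur. The marginal of $\mu$ in the cube has density at most $e^{C\beta\ell^{d-1}}$ with respect to $\mu_\ell$. By Jensen's inequality, and expanding $e^X=\prod_i(1+(e-1)\mathbf 1_{E_i})$,
\[
n_\ell\,\mu(E)\le\log\mu(e^X)\le C\beta\ell^{d-1}+n_\ell\log\big(1+(e-1)q\big).
\]
Letting $\ell\to\infty$ proves the claim. So \eqref{eq:joint} and \eqref{eq:joint2} with $|I|=1$ hold for $\mu$, up to a factor $2$. This completes the proof of Lemma \ref{lem:tails}.

For the nearest neighbour model and even $\ell$, Gaussian domination \cite{FSS} states that $\mu_\ell(e^{\beta\langle\varphi,\nabla S^k\rangle})\le e^{\beta\|\varphi\|^2/2}$ for all real $\varphi$ and all $k$. Hence \eqref{eq:joint} holds with $\nabla S^k$ in place of $j$. By the claim, $\mu(\langle\varphi,\nabla S^k\rangle^2)\le CT\|\varphi\|^2$ for finitely supported $\varphi$. The Poincar\'e inequality in $B_{2r}$ and duality give $M_r^k-M_{2r}^k=\langle\varphi,\nabla S^k\rangle$, for some $\varphi$ supported in $B_{2r}$ with $\|\varphi\|^2\le Cr^{2-d}$. Summing the $L^2(\mu)$ norms over the scales $r,2r,4r,\dots$ proves Lemma \ref{lem:IR}. \qed

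\section{Parabolic estimates}\label{app:par}

We prove Lemma \ref{lem:par} by Campanato's method \cite{Cam}, which allows complex coefficients.

\subsubsection*{Caccioppoli's inequality}
Take a cutoff $\chi$ equal to $1$ on $Q_{3R/4}$ and supported in $Q_{7R/8}$, with $|\nabla\chi|\le C/R$ and $|\partial_s\chi|\le C/R^2$. Multiply \eqref{eq:par} by $\chi^2w^*$, where $w^*$ is the complex conjugate, and sum by parts using
\[
\nabla_b(\chi^2w^*)=\tfrac12(\chi_x^2+\chi_y^2)\nabla_bw^*+\tfrac12(\chi_x+\chi_y)(w^*_x+w^*_y)\nabla_b\chi .
\]
Since $\operatorname{Re}A\ge1/2$, Young's inequality gives \eqref{eq:cacc}. The same proof works with any fixed ratio in place of $3/4$.

If $h$ is a solution with $A\equiv1$, so are its finite differences, and $\partial_sh$ is a linear combination of second differences. Iterating \eqref{eq:cacc} a bounded number of times and applying the Sobolev inequality gives, for $R\ge R_0$ with $R_0$ large,
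\begin{equation}\label{eq:smooth}
\sup_{Q_{R/4}}\big(R|\nabla h|+R^2|\partial_sh|\big)\le C[h]_R .
\end{equation}

\subsubsection*{Decay of the mean oscillation}
Let $w$ be a solution in $Q_R$, and put $\Omega(r)=\inf_{a\in\C}[w-a]_r$. For $2R_0\le r\le R$, let $v$ solve
\[
\partial_sv=-\nabla^*\big(\nabla v+\mathbf 1_{Q_{r/2}}(A-1)\nabla w\big)
\]
on $\Z^d$, starting from $0$ at the initial time of $Q_{r/2}$. By \eqref{eq:energy} and \eqref{eq:cacc}, $\sup_s\|v\|\le C\epsilon r^{d/2}\Omega(r)$. The difference $w-v$ is a solution in $Q_{r/2}$ with $A\equiv1$. So \eqref{eq:smooth} gives, for $1/r\le\lambda\le1/8$,
\[
\Omega(\lambda r)\le C\big(\lambda+\epsilon\lambda^{-d/2}\big)\Omega(r).
\]
Choose $\lambda$, and then $\epsilon$, so that the factor on the right is at most $\lambda^{1/2}$. Iteration yields
\begin{equation}\label{eq:camp}
\Omega(r)\le C(r/R)^{1/2}[w]_R,\qquad 1\le r\le R .
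\end{equation}

\subsubsection*{Pointwise bounds}
Let $R\ge R_0$, increasing $R_0$ if necessary. For $z\in Q_{R/2}$ and $1\le r\le R/2$, let $w_r(z)$ be the average of $w$ over the cylinder of radius $r$ whose top is centred at $z$. The bound \eqref{eq:camp} holds for these cylinders too. Hence $|w_r(z)-w_{r'}(z)|\le C(r/R)^{1/2}[w]_R$ for $r'\in[r/2,r]$ with $r'\ge1$.

By \eqref{eq:par}, $|\partial_sw_x|\le C\max_{|y-x|\le r_0}|w_y-a|$ for any constant $a$. Integrating over a unit time interval bounds $|w(z)-a|$ by $C$ times the $L^2$ norm of $w-a$ on the cylinder of radius $r_0+1$ at $z$. Summing over dyadic scales, we obtain
\[
|w(z)-w_r(z)|\le C(r/R)^{1/2}[w]_R .
\]
Taking $r=R/2$ gives
\begin{equation}\label{eq:sup}
\sup_{Q_{R/2}}|w|\le C[w]_R .
\end{equation}
For $z,z'\in Q_r$, both cylinders lie in $Q_{2r}$, so $|w_r(z)-w_r(z')|\le C\Omega(2r)$. This proves \eqref{eq:holder} for $R\ge R_0$ and $r\le R/2$. In the remaining cases \eqref{eq:holder} is trivial.

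\subsubsection*{The torus}
The mean of $w$ is conserved. If it is zero, the Poincar\'e inequality gives $\|w(s)\|\le e^{-2cs/\ell^2}\|w(0)\|$. Let $R=\min(\sqrt{s/2},\ell/4)$. If $R<R_0$, this already implies \eqref{eq:decay}. Otherwise, apply \eqref{eq:sup} in the cylinder of radius $R$ with top at $(s,x)$, where
\[
[w]_R\le R^{-d/2}e^{-cs/\ell^2}\|w(0)\| .
\]
This proves \eqref{eq:decay}. \qed

\end{document}
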